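\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\ZT}{\mathbb Z/2}
\newcommand{\bp}{\mathbf p}
\newcommand{\bc}{\mathbf c}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
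\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}

\title{Density of critical $\ZT$ eigensections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $n\ge2$ the configurations of $2n$ points on $S^2$ which carry a critical $\ZT$ eigensection of the Laplacian are dense. Thus any $2n$ rays in $\R^3$ become, after an arbitrarily small perturbation, the branching set of a homogeneous $\ZT$ harmonic $1$-form. No symmetry is used, and the eigensections are minimal and non-degenerate, hence rigid. For large $\ell$, every open set of configurations carries at least $c\,\ell^{4n-3}\log\ell$ of them with degree between $\ell$ and $\ell+1$. The proof identifies the high-frequency limit of the eigenvalue problem with a finite-dimensional problem on an arrangement of great circles. For four points this gives a quantisation condition for critical eigensections.
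\end{abstract}

\maketitle

\section{Introduction}

$\ZT$ harmonic forms and spinors describe the loss of compactness in several gauge theories \cite{T13,HW}. Closely related two-valued harmonic functions govern branch points of minimal submanifolds \cite{FMM} and free boundary points in the thin obstacle problem \cite{FS}. In all these problems the branching set is one of the unknowns, and a basic question is which singularities it can have. In dimension three, Taubes' blow-up analysis \cite{T14} turns this question into an overdetermined eigenvalue problem on the $2$-sphere.

The problem is the following. Let $\cC_{2n}$ be the space of configurations of $2n$ distinct points on the round sphere. For $\bp\in\cC_{2n}$ denote by $\cI_\bp\to S^2\setminus\bp$ the flat real line bundle whose monodromy around each point is $-1$. A non-zero section $f$ of $\cI_\bp$ is a \emph{critical eigensection of degree} $\mu>0$ if
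\[
\Delta f=\mu(\mu+1)f\qquad\text{and}\qquad |f|\le C\dist(\cdot,\bp)^{3/2}.
\]
We then call $\bp$, and also the pair $(\bp,\mu)$, critical. In this case $d\big(|x|^\mu f(x/|x|)\big)$ is a homogeneous $\ZT$ harmonic $1$-form on $\R^3$ branching along the rays through $\bp$. The eigensection is \emph{non-degenerate} if it vanishes to order exactly $3/2$ at each point of $\bp$. It is \emph{minimal} if its eigenspace has the least possible dimension, which is four.

Taubes and Wu \cite{TW20} found the first critical configurations with $n\ge2$, at the vertices of Platonic solids. In \cite{TW21} they set up a min-max theory in order to find further ones, but could not exclude that the points coalesce. Chen and He \cite{CH} obtained infinitely many critical configurations for each $n\ge2$ inside a family with dihedral symmetry, and Franceschini and Savin \cite{FS} constructed symmetric examples supported on a great circle; see \cite{HS} for numerical experiments. To our knowledge, every critical configuration identified so far is symmetric, and symmetry is what makes it critical. Much more flexible constructions of $\ZT$ harmonic forms exist when the metric is allowed to vary \cite{CH2}, but tangent cones are Euclidean and do not have this freedom.

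The known general results suggest that critical configurations are scarce. Their complement is residual in $\cC_{2n}$, and no configuration of four points containing an antipodal pair is critical \cite{CH}. Haydys, He and Salm \cite{HHS} proved that a minimal non-degenerate critical eigensection is deformation rigid: up to rotation, its configuration is the only nearby one which is critical with a nearby degree. Chen and He also raised the question whether critical configurations are isolated when the degree is not restricted \cite[Section 3.1]{CH}.

In this article we determine the closure of the set of critical configurations. The main result is proved on Page~\pageref{pf:main}.

\begin{theorem}\label{thm:dense}
For every $n\ge2$, the configurations which carry a minimal non-degenerate critical $\ZT$ eigensection are dense in $\cC_{2n}$.
\end{theorem}

So the branching rays of homogeneous $\ZT$ harmonic $1$-forms obey no balancing condition, nor any other non-trivial closed condition, once there are at least four of them. No critical configuration with $n\ge2$ is isolated modulo rotations. For every $n\ge2$ there are critical configurations without any symmetry, and infinitely many eigensections to which the rigidity theorem of \cite{HHS} applies.

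We prove a quantitative statement. Call $\bp=(p_1,\dots,p_{2n})$ \emph{generic} if any three of the vectors $p_j\in\R^3$ are linearly independent and
\[
p_j\cdot p_k\ne0,\qquad (p_j\times p_k)\cdot(p_l\times p_m)\ne0\qquad\text{whenever } j\ne k,\ l\ne m.
\]
Generic configurations form an open dense set. Fix a generic $\bp^*\in\cC_{2n}$, $n\ge2$, and a number $\alpha\in(0,1)\setminus\{\frac12\}$.

\begin{theorem}\label{thm:count}\leavevmode
\begin{enumerate}
\item There is a constant $C$ such that for every large integer $\ell$ some pair $(\bp,\mu)$ with
\[
\dist(\bp,\bp^*)\le C\ell^{-1/2},\qquad |\mu-\ell-\alpha|\le 1/\log\ell
\]
carries a minimal non-degenerate critical eigensection.
\item For any neighbourhoods $U$ of $\bp^*$ and $J$ of $\alpha$ there is $c>0$ such that for every large integer $\ell$ at least $c\,\ell^{4n-3}\log\ell$ pairs in $U\times(\ell+J)$, no two of them related by a rotation, carry such an eigensection.
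\end{enumerate}
\end{theorem}

In particular, for each $n\ge2$ the gaps in the set of critical degrees tend to zero at infinity. By contrast, the frequencies of the thin obstacle problem avoid all the intervals $(2k,2k+1)$ \cite{FS}.

The eigensections are located by the following phases. Put
\[
d_{jk}=\dist(p_j,p_k),\qquad \sigma_{jk}=\sgn\prod_{l\ne j,k}\det(p_j,p_k,p_l),\qquad s(\mu)=\frac1\pi\log|\tan\pi\mu|,
\]
and define a point $\Phi(\bp,\mu)$ of the torus $\T=(\R/2\pi\Z)^{\binom{2n}2}$ by
\begin{equation}\label{eq:phase}
\Phi_{jk}(\bp,\mu)=-\mu\,d_{jk}+\sigma_{jk}\,s(\mu)\log\mu+\theta_{jk},\qquad j<k.
\end{equation}
The constants $\theta_{jk}$ depend on $(\bp^*,\alpha)$ and are given in \eqref{eq:theta}. A sequence of pairs $(\bp,\mu)$ is \emph{admissible} if $\bp\to\bp^*$, $\mu\to\infty$, and the fractional part of $\mu$ tends to $\alpha$. We always suppress the index of such a sequence. For four points the phases give a condition which is both necessary and sufficient.

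\begin{theorem}\label{thm:four}
Let $n=2$, and let $\Lambda\subset\T$ consist of the eight points with $e^{i\Phi_{jk}}=\varepsilon_j\varepsilon_k$ for some signs $\varepsilon_j$. Along any admissible sequence of critical pairs,
\[
\dist\big(\Phi(\bp,\mu),\Lambda\big)\to0.
\]
Conversely, if an admissible sequence has this property, then there are pairs $(\bp',\mu')$ with $\dist(\bp',\bp)=o(1/\mu)$ and $\mu'-\mu=o(1/\log\mu)$ which carry minimal non-degenerate critical eigensections.
\end{theorem}

We do not prove an upper bound to match Theorem~\ref{thm:count}(2), and we say nothing about sequences of degrees which approach $\frac12\Z$.

The proof attaches a holomorphic function to each branch point by integrating $f$ against the harmonic functions $(x\cdot\zeta)^\mu$, where $\zeta$ is a null vector. As $\mu\to\infty$, these become explicit multiples of Laurent polynomials on the great circles $p_j^\perp$, and the values at the crossings of the circles differ by the phases \eqref{eq:phase}. We solve the limiting problem in Section~\ref{sec:limit} and prove convergence in Section~\ref{sec:asymptotics}. In Section~\ref{sec:density} we perturb the limiting solutions to exact ones and show that the phases equidistribute.

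Several ideas come from elsewhere. Donaldson \cite{Don} used twistor integrals to construct $\ZT$ harmonic functions branching along an ellipse. Our transform is a spherical analogue of the period functions of Lewis and Zagier \cite{LZ}. The link between branched solutions of elliptic equations and monodromy problems is due to Sato, Miwa and Jimbo \cite{SMJ}. The use of parabolic cylinder functions at a saddle point is taken from the work of Its and of Deift and Zhou; see \cite{DZ}. Proposition~\ref{prop:rotation} is a variant of the divergence identity of \cite{TW21}, and Proposition~\ref{prop:transverse} is modelled on the transversality statement of \cite{HHS}.

\section{Background on \texorpdfstring{$\ZT$}{Z/2} eigensections}

In this section we fix notation, following \cite{TW20,TW21}, and enlarge the eigenspaces by allowing poles. Throughout, $N=2n\ge4$, $\Delta=d^*d$ and $\lambda=\mu(\mu+1)$ with $\mu>3$. Configurations are ordered and close to $\bp^*$. Dimensions are real unless stated otherwise.

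\subsection{Local expansions}
Let $\HH_\bp$ be the completion of the compactly supported smooth sections of $\cI_\bp$ in the Dirichlet norm. It embeds compactly in $L^2$. We write $V_\lambda\subset\HH_\bp$ for the kernel of $\Delta-\lambda$.

For each $j$, rotate $p_j$ to the north pole and let $z=z_j=(x_1+ix_2)/(1+x_3)$. Identify sections of $\cI_\bp$ near $p_j$ with odd functions of $z^{1/2}$. We make these choices for $\bp^*$ and carry them over to $\bp$ by diffeomorphisms which depend smoothly on $\bp$, are rotations near each $p_j^*$, and reduce to the identity for $\bp=\bp^*$.

The equation $\Delta f=\lambda f$ reads $(1+|z|^2)^2\partial_z\partial_{\bar z}f+\lambda f=0$. For $m\in\Z+\frac12$ it has the solutions
\[
u_m=z^m\,{}_2F_1\Big(-\mu,\mu+1;m+1;\frac{|z|^2}{1+|z|^2}\Big)=z^m\Big(1-\frac{\lambda}{m+1}|z|^2+\cdots\Big).
\]
Let $\cM(\bp,\mu)$ be the space of sections of $\cI_\bp$ with $\Delta f=\lambda f$ and $|f|\le C\dist(\cdot,\bp)^{-3/2}$. By separation of variables, each $f\in\cM(\bp,\mu)$ has a convergent expansion
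\[
f=2\Re\sum_{m\ge-3/2}a_{j,m}(f)\,u_m\qquad\text{near }p_j.
\]
We rescale the coefficients by setting
\[
c_{j,m}(f)=\gamma_m\,a_{j,m}(f),\qquad \gamma_m=\frac{\Gamma(m+1)\Gamma(\mu+1)}{\Gamma(m+\mu+1)},
\]
and write $c_m=(c_{1,m},\dots,c_{N,m})$.

\begin{definition}
The \emph{jet} of $f\in\cM(\bp,\mu)$ is $\bc(f)=(c_{-3/2},c_{-1/2},c_{1/2},c_{3/2})\in\C^{4N}$. The real subspace of $\C^{4N}$ formed by all jets is denoted by $\cL(\bp,\mu)$.
\end{definition}

Thus $f\in V_\lambda$ if and only if $c_{-3/2}=c_{-1/2}=0$. A non-zero $f\in V_\lambda$ is critical if $c_{1/2}=0$, and it is then non-degenerate if no $c_{j,3/2}$ vanishes. Green's formula on the complement of small discs gives
\begin{equation}\label{eq:green}
\sum_j\sum_{|m|\le3/2}m\,\Re\big(a_{j,m}(f)\,a_{j,-m}(f')\big)=0\qquad\text{for }f,f'\in\cM(\bp,\mu).
\end{equation}

\subsection{Deformations of jets}
Unlike the eigenspace, the space of jets has constant dimension.

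\begin{proposition}\label{prop:jets}
We have $\dim\cL(\bp,\mu)=4N$. As a map into the Grassmannian, $\cL$ is continuous at every $(\bp,\mu)$ such that $\bc$ is injective on $\cM(\bp,\mu)$.
\end{proposition}

\begin{proof}
Given $c_-=(c_{-3/2},c_{-1/2})$, cut off the corresponding combinations of $u_{-3/2}$ and $u_{-1/2}$ to obtain a section $f_0$. The elements of $\cM$ with this singular part are the sums $f_0+f_1$ with $f_1\in\HH_\bp$ and $(\Delta-\lambda)f_1=-(\Delta-\lambda)f_0$. By the Fredholm alternative and Green's formula, $f_1$ exists if and only if $c_-$ annihilates $\bc(V_\lambda)$ under the pairing in \eqref{eq:green}. This pairing between $c_-$ and $(c_{1/2},c_{3/2})$ is perfect. Hence the projection of $\cL$ to $c_-$ has rank $4N-\dim\bc(V_\lambda)$. Its kernel is $\bc(V_\lambda)$, so $\dim\cL=4N$.

Now let $(\bp',\mu')\to(\bp,\mu)$, and take $f=f_0+f_1\in\cM(\bp',\mu')$ with $|c_-|+\|f_1\|_{L^2}=1$. The equation bounds the Dirichlet norm of $f_1$. By the compact embedding and elliptic estimates, a subsequence of $f$ converges smoothly away from $\bp$ to a non-zero element of $\cM(\bp,\mu)$. The jets converge as well, since they are determined by the Cauchy data on fixed circles. By injectivity their limit is non-zero. So every limit of unit vectors in $\cL(\bp',\mu')$ lies in $\cL(\bp,\mu)$. As the dimension is constant, this proves continuity.
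\end{proof}

For $\xi\in\R^3$ let $L_\xi$ be the vector field $x\mapsto\xi\times x$, and put $x_j(\xi)=dz_j(\xi\times p_j)\in\C$.

\begin{proposition}\label{prop:rotation}
If $f\in\cM(\bp,\mu)$ has $c_{-3/2}=c_{1/2}=0$, then for all $\xi\in\R^3$
\[
\sum_j\Re\big(x_j(\xi)\,c_{j,3/2}\,c_{j,-1/2}\big)=\frac{2\mu+1}{4\mu+6}\sum_j\Re\big(\overline{x_j(\xi)}\,c_{j,-1/2}^2\big).
\]
\end{proposition}

\begin{proof}
Near $p_j$ we have $L_\xi=x_jL_-+\bar x_jL_++(\xi\cdot p_j)\,\partial_{\arg z}$, where $L_-=\partial_z+\bar z^2\partial_{\bar z}$ and $L_+=z^2\partial_z+\partial_{\bar z}$. These operators commute with $\Delta$. Comparing leading terms gives $L_-u_m=mu_{m-1}$ and $L_+u_m=(m-\frac\lambda{m+1})u_{m+1}$. Hence $L_\xi f\in\cM$, and
\[
a_{j,-3/2}(L_\xi f)=-\tfrac12x_ja_{j,-1/2},\qquad a_{j,1/2}(L_\xi f)=\tfrac32x_ja_{j,3/2}-(2\lambda+\tfrac12)\bar x_ja_{j,-1/2}.
\]
With $f'=L_\xi f$, identity \eqref{eq:green} becomes
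\[
\sum_j\Re\big(-\tfrac32x_ja_{j,3/2}a_{j,-1/2}+(\mu+\tfrac12)^2\bar x_ja_{j,-1/2}^2\big)=0.
\]
It remains to use $\gamma_{-1/2}/\gamma_{3/2}=\frac43(\mu+\frac12)(\mu+\frac32)$.
\end{proof}

\section{The limiting problem}\label{sec:limit}

In this section $\bp=\bp^*$, $T=\tan\pi\alpha$ and $s=s(\alpha)$, so that $|T|=e^{\pi s}$.

\subsection{Laurent polynomials on great circles}
Let $C_j=\{t\in S^2:p_j\cdot t=0\}$. In the coordinate $w=w_j=z_j(t)$ this is the unit circle. The circles $C_j$ and $C_k$ meet at the two \emph{nodes}
\[
t_{jk}=\frac{p_j\times p_k}{\sin d_{jk}}\qquad\text{and}\qquad t_{kj}=-t_{jk},
\]
and no three of the circles have a common point. Put
\[
w_{jk}=z_j(t_{jk}),\qquad \varpi_{jk}=\sin d_{jk}\prod_{l\ne j,k}p_l\cdot t_{jk},\qquad \nu_{jk}=-\tfrac12-i\sigma_{jk}s.
\]
The sign of $\varpi_{jk}$ is $\sigma_{jk}$, and $\varpi_{kj}=\varpi_{jk}$ because $N$ is even. On $C_j$ we have
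\begin{equation}\label{eq:linear}
i\,\xi\cdot t=\overline{x_j(\xi)}\,w-x_j(\xi)\,w^{-1},\qquad p_k\cdot t=-\sin d_{jk}\sin\phi\quad\text{for }w=w_{jk}e^{i\phi}.
\end{equation}

Let $\Pi_j(w)$ be the Laurent polynomial which equals $\prod_{k\ne j}p_k\cdot t$ on $C_j$. It is a constant multiple of $w^{1-N}\prod_{k\ne j}(1-w^2/w_{jk}^2)$. For $|w|\le1$ define an odd function of $w^{1/2}$ by
\[
Y_j(w)=\kappa_j\,w^{n-1/2}\prod_{k\ne j}(1-w/w_{jk})^{\nu_{jk}}(1+w/w_{jk})^{\bar\nu_{jk}}.
\]
The powers in the product are principal, and $\kappa_j$ is a fixed constant such that $\kappa_j^2w^{N-1}\Pi_j(w)$ equals $(-1)^n\sgn T$ at $w=0$. For an odd function $g$ of $w^{1/2}$ write $g^\vee(w)=g(e^{-i\pi}w)$.

\begin{lemma}\label{lem:Y}
We have $Y_jY_j^\vee=i\sgn T/\Pi_j$. On $C_j$, with $\sigma=\sgn\Pi_j$, we have
\[
|Y_j|^2=|T|^\sigma/|\Pi_j|\qquad\text{and}\qquad Y_j=i\sigma T^\sigma\,\overline{Y_j^\vee}.
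\]
\end{lemma}

\begin{proof}
The first identity follows from $\nu_{jk}+\bar\nu_{jk}=-1$ and the choice of $\kappa_j$. By \eqref{eq:linear}, the argument of $(1-w/w_{jk})/(1+w/w_{jk})$ on $C_j$ is $\frac\pi2\sgn(p_k\cdot t)$. Therefore
\[
|\Pi_j|\,|Y_j|^2=\exp\Big(\pi s\sum_{k\ne j}\sigma_{jk}\sgn(p_k\cdot t)\Big).
\]
The sum and $\sgn\Pi_j$ are step functions with the same jumps, and both are odd in $t$. So they are equal, which proves the second identity. The third follows from $Y_j/\overline{Y_j^\vee}=|Y_j|^2/\overline{Y_jY_j^\vee}$.
\end{proof}

Let $\cP_r$ be the space of Laurent polynomials with exponents in $[-r,r]$ which satisfy $R(-w)=\overline{R(w)}$ for $|w|=1$. It has dimension $2r+1$ for $r\ge0$, and $\cP_{-1}=0$. In a tuple $R=(R_1,\dots,R_N)\in\cP_r^N$ we regard $R_j$ as a function on $C_j$. For $\Phi\in\T$ put
\[
W_r(\Phi)=\big\{R\in\cP_r^N:\ R_k(t_{jk})=e^{i\Phi_{jk}}R_j(t_{jk})\text{ for all }j<k\big\}.
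\]
Define the jet $\bc(R)\in\C^{4N}$ of $R\in\cP_{n+1}^N$ by the expansions
\[
Y_jR_j=\sum_{m\ge-3/2}c_{j,m}(R)\,w^m.
\]
For $1\le r\le4$, the first $r$ coefficients of this series vanish if and only if $R_j\in\cP_{n+1-r}$. Thus $W_{n+1}$, $W_{n-1}$ and $W_{n-2}$ are the models for $\cM$, for $V_\lambda$ and for the critical eigensections respectively. We set $\cL_\infty(\Phi)=\bc(W_{n+1}(\Phi))$.

The counterpart of \eqref{eq:green} involves the non-degenerate bilinear form
\[
\Omega(\bc',\bc)=\sgn T\sum_j\sum_{|m|\le3/2}(-1)^{m-1/2}\,\Re\big(c'_{j,m}c_{j,-m}\big).
\]

\begin{lemma}\label{lem:residue}
For all $R',R\in\cP_{n+1}^N$,
\begin{equation}\label{eq:residue}
\Omega\big(\bc(R'),\bc(R)\big)=\sum_{j<k}\frac{\Im\big(R_k'\overline{R_k}-R_j'\overline{R_j}\big)(t_{jk})}{\varpi_{jk}}.
\end{equation}
On the open set where $W_{n-3}(\Phi)=0$, the map $\bc$ is injective on $W_{n+1}(\Phi)$, and both $W_{n+1}(\Phi)$ and $\cL_\infty(\Phi)$ have dimension $4N$ and depend smoothly on $\Phi$.
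\end{lemma}

\begin{proof}
Let $\psi_j(w)=R_j'(w)R_j(-w)/\Pi_j(w)$, and consider the residues of $\psi_j\,dw/w$. Lemma~\ref{lem:Y} gives $(Y_jR_j')(Y_jR_j)^\vee=i\sgn T\,\psi_j$. So the residue at $0$ is
\[
\sgn T\sum_m(-1)^{m-1/2}c_{j,m}(R')\,c_{j,-m}(R).
\]
Since $\psi_j(-1/\bar w)=-\overline{\psi_j(w)}$, the residue at $\infty$ is its complex conjugate. By \eqref{eq:linear} the residue at $w_{jk}$ is $-i(R_j'\overline{R_j})(t_{jk})/\varpi_{jk}$, and the residue at $-w_{jk}$ is the conjugate of this. Apply the residue theorem, sum over $j$, and use $t_{kj}=-t_{jk}$. This gives \eqref{eq:residue}.

In particular $\Omega$ vanishes on $\cL_\infty(\Phi)$, so $\dim\cL_\infty(\Phi)\le4N$. Counting equations gives $\dim W_{n+1}(\Phi)\ge N(N+3)-N(N-1)=4N$. The kernel of $\bc$ on $W_{n+1}(\Phi)$ is $W_{n-3}(\Phi)$, and the remaining claims follow.
\end{proof}

\subsection{Regular phases}
The following notion is the model for a minimal non-degenerate critical eigensection.

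\begin{definition}
A point $\Phi^*\in\T$ is \emph{regular} if $\dim W_{n-1}(\Phi^*)=4$ and there is $R^*\in W_{n-2}(\Phi^*)$ such that $R_j^*\notin\cP_{n-3}$ and $R_j^*(t_{jk})\ne0$ for all $j\ne k$.
\end{definition}

For such an $R^*$, the tuples $(a+i\xi\cdot t)R^*$ with $a\in\R$ and $\xi\in\R^3$ form a $4$-dimensional subspace of $W_{n-1}(\Phi^*)$. The $j$-th component of such a tuple lies in $\cP_{n-2}$ only if $\xi\times p_j=0$. Hence for regular $\Phi^*$
\begin{equation}\label{eq:regular}
W_{n-1}(\Phi^*)=\{(a+i\xi\cdot t)R^*\},\qquad W_{n-2}(\Phi^*)=\R R^*,\qquad W_{n-3}(\Phi^*)=0.
\end{equation}

\begin{proposition}\label{prop:regular}
Regular points exist. For $n=2$, every point of $\Lambda$ is regular.
\end{proposition}

\begin{proof}
Choose $h_1,\dots,h_{n-2}\in\C^3$ outside a proper real algebraic subset, which will be determined in the course of the proof. Put $h_{l+n-2}=\bar h_l$ and
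\[
H(t)=\prod_{l=1}^{N-4}h_l\cdot t.
\]
Then $H\ge0$ on $S^2$, and we may assume that $H>0$ at the nodes. For $l\le n-2$ we may also assume that the restriction of $h_l\cdot t$ to $C_j$, as a Laurent polynomial, has two zeros $\pm\beta\in\C\setminus\{0\}$. The function $F(w)=(w-\beta)(w^{-1}+\bar\beta)$ lies in $\cP_1\setminus\cP_0$. On $C_j$, the Laurent polynomials $|F|^2=F(w)F(-w)$ and $|h_l\cdot t|^2$ have the same zeros, so they differ by a positive factor. Multiplying these functions $F$, we obtain $R_j^*\in\cP_{n-2}\setminus\cP_{n-3}$ with
\[
|R_j^*|^2=H\qquad\text{on }C_j.
\]
Thus $R^*\in W_{n-2}(\Phi^*)$ for a unique $\Phi^*$. For $n=2$ we have $H=1$, the $R_j^*$ are arbitrary signs, and $\Phi^*$ is an arbitrary point of $\Lambda$. We must show that $\dim W_{n-1}(\Phi^*)\le4$.

Let $R\in W_{n-1}(\Phi^*)$. The functions $R_j\overline{R_j^*}\in\cP_{N-3}$ agree at the nodes and define a function $G$ on $\bigcup C_j$. Its odd and even parts extend to forms of degrees $N-3$ and $N-4$ on each plane $p_j^\perp$. Forms of a given degree on these planes which agree on the pairwise intersections come from one form on $\R^3$. To see this, subtract an extension of the form on the last plane, divide the other forms by $p_N\cdot t$, and use induction. Hence $G=A+B$, where $A$ and $B$ are complex forms of degrees $N-3$ and $N-4$ in three variables.

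Put $y_{jl}=p_j\times h_l$. On the complexification of $C_j$, the zeros of $h_l\cdot t$ are the two points $y_{jl}/\rho_{jl}$ with $\rho_{jl}^2=y_{jl}\cdot y_{jl}$. By construction, $R_j^*(-w)$ vanishes at one of them. For this choice of the square roots,
\begin{equation}\label{eq:interp}
A(y_{jl})+\rho_{jl}B(y_{jl})=0,\qquad (j,l)\in Z:=\{1,\dots,N\}\times\{1,\dots,N-4\}.
\end{equation}
These are $N(N-4)$ equations in $\binom{N-1}2+\binom{N-2}2=N(N-4)+4$ complex unknowns. The map $R\mapsto G$ is injective. Also, real-linearly independent functions with $G(-t)=\overline{G(t)}$ are complex-linearly independent. So it suffices to show that the equations \eqref{eq:interp} are independent. For $n=2$ there is nothing to prove.

For $n>2$, regard $h_1,\dots,h_{N-4}$ for the moment as independent complex variables. Split $Z$ into $Z_A=\{j\le l+2\}$ and $Z_B=\{j>l+2\}$. Suppose that the lines $p_j^\perp$ and $h_l^\perp$ in $\mathbb{CP}^2$ are in general position and that $A$ vanishes at the points indexed by $Z_A$. It then has $N-2$ zeros on $h_{N-4}^\perp$, so it is divisible by $h_{N-4}\cdot t$. The quotient has $N-3$ zeros on the next line, and so on. Hence $H$ divides $A$. Evaluation on $Z_A$ therefore has a kernel of complex dimension $3$, and it is surjective because $|Z_A|=\binom{N-1}2-3$. In the same way, starting from $l=1$, evaluation of $B$ on $Z_B$ has kernel $\C H$, and it is surjective because $|Z_B|=\binom{N-2}2-1$.

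Select monomials in $A$ and in $B$ on which these two evaluations are invertible for general $h$. By Laplace expansion, the corresponding maximal minor of \eqref{eq:interp} has the form
\[
\sum_{S\subset Z}D_S(h)\prod_{(j,l)\in S}\rho_{jl},
\]
where the $D_S$ are polynomials and $D_{Z_B}\ne0$. Up to a constant, $\rho_{jl}^2=(\zeta_j\cdot h_l)(\bar\zeta_j\cdot h_l)$, where $\zeta_j$ is a null vector orthogonal to $p_j$. No two of these $2N(N-4)$ linear forms are proportional. Thus no non-empty product of distinct $\rho_{jl}^2$ is a square in $\C(h)$. By Kummer theory the products $\prod_S\rho_{jl}$ are linearly independent over $\C(h)$, and the minor is non-zero. Its norm, which is the product of the minors for all choices of square roots, is then a non-zero polynomial in $h$. This polynomial does not vanish identically on the real form $\{h_{l+n-2}=\bar h_l\}$, and we choose $h$ where it is non-zero.
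\end{proof}

\subsection{Transversality}
Fix a regular $\Phi^*$. Put $\bc^*=\bc(R^*)$ and $b_j=c_{j,3/2}(R^*)\ne0$, and define
\[
\cE=\big\{\big(\overline{x_j(\xi)b_j}\big)_j:\xi\in\R^3\big\}\subset\C^N,\qquad \cZ=\{\bc:\ c_{-3/2}=c_{1/2}=0,\ c_{-1/2}\in\cE\}.
\]
Then $\dim\cE=3$ and $\dim\C^{4N}/\cZ=6N-3$. The condition $\bc\in\cZ$ omits three of the equations for criticality. We will recover them from Proposition~\ref{prop:rotation}.

Let $\cV\subset T_{\bp^*}(S^2)^N$ be a complement to the infinitesimal rotations, and let $\cU$ be the orthogonal complement of $\bc^*$ in $\cL_\infty(\Phi^*)$. Denote by $\dot d_{jk}(v)$ the derivative of $d_{jk}$ in the direction $v$. For small $(v,\tau,u)\in\cV\times\R\times\cU$ set
\[
\Phi^{v,\tau}_{jk}=\Phi_{jk}^*-\dot d_{jk}(v)+\tau\sigma_{jk},\qquad F_\infty(v,\tau,u)=\pr_{\cL_\infty(\Phi^{v,\tau})}(\bc^*+u)\mod\cZ,
\]
where $\pr$ is the orthogonal projection. The map $F_\infty$ is smooth by Lemma~\ref{lem:residue}, and $F_\infty(0)=0$.

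\begin{proposition}\label{prop:transverse}
The derivative of $F_\infty$ at $0$ is an isomorphism.
\end{proposition}

\begin{proof}
The domain has dimension $(2N-3)+1+(4N-1)=6N-3$, so it is enough to prove injectivity. Let $(v,\tau,u)$ lie in the kernel. The projection in the definition of $F_\infty$ is the jet of a unique element of $W_{n+1}$. Differentiating this element gives $\dot R\in\cP_{n+1}^N$ with $\bc(\dot R)\in\cZ$ and
\[
\dot R_k/R_k^*-\dot R_j/R_j^*=i\big(\tau\sigma_{jk}-\dot d_{jk}(v)\big)\qquad\text{at }t_{jk}.
\]
Write $v_j=\xi_j\times p_j$. Differentiating $\cos d_{jk}=p_j\cdot p_k$ gives $\dot d_{jk}(v)=(\xi_k-\xi_j)\cdot t_{jk}$. So $R_j'=\dot R_j+i(\xi_j\cdot t)R_j^*$ satisfies
\[
R_k'/R_k^*-R_j'/R_j^*=i\tau\sigma_{jk}\ \text{ at }t_{jk},\qquad c_{-3/2}(R')=0,\qquad c_{-1/2}(R')=c_{-1/2}(\dot R)\in\cE.
\]
Applying \eqref{eq:residue} to $R'$ and $R^*$, we find
\[
0=\tau\sum_{j<k}\frac{|R_j^*(t_{jk})|^2}{|\varpi_{jk}|}.
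\]
Hence $\tau=0$ and $R'\in W_n(\Phi^*)$.

Next apply \eqref{eq:residue} to $R'$ and $i(\xi\cdot t)R^*\in W_{n-1}(\Phi^*)$. By \eqref{eq:linear} the latter has $c_{j,1/2}=-x_j(\xi)b_j$. Therefore $\sum_j\Re\big(x_j(\xi)b_j\,c_{j,-1/2}(R')\big)=0$ for all $\xi$. So $c_{-1/2}(R')$ is orthogonal to $\cE$, and it vanishes. It follows that $R'\in W_{n-1}(\Phi^*)$ and $\dot R\in\cP_{n-2}^N$. By \eqref{eq:regular} there are $a$ and $\xi$ with $\dot R_j=(a+i(\xi-\xi_j)\cdot t)R_j^*$, and then $(\xi-\xi_j)\times p_j=0$ for all $j$. Thus $v$ is an infinitesimal rotation, and $v=0$. Finally $u=\bc(\dot R)=a\bc^*$, so $u=0$.
\end{proof}

\section{High-frequency asymptotics}\label{sec:asymptotics}

In this section we prove that the problem just studied is the limit of the eigenvalue problem.

\begin{proposition}\label{prop:limit}
Consider an admissible sequence with $\Phi(\bp,\mu)\to\Phi$ in $\T$, and non-zero sections $f\in\cM(\bp,\mu)$. After rescaling $f$ and passing to a subsequence, $\bc(f)\to\bc(R)$ for some non-zero $R\in W_{n+1}(\Phi)$.
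\end{proposition}

\begin{corollary}\label{cor:limit}
If in addition $W_{n-3}(\Phi)=0$, then $\bc$ is eventually injective on $\cM(\bp,\mu)$, and $\cL(\bp,\mu)\to\cL_\infty(\Phi)$.
\end{corollary}

\begin{proof}
In this case $\bc(R)\ne0$ in Proposition~\ref{prop:limit}. This gives injectivity, and shows that every limit of unit vectors in $\cL(\bp,\mu)$ lies in $\cL_\infty(\Phi)$. Both spaces have dimension $4N$.
\end{proof}

Below, the circles $C_j$, the nodes and the coordinates are those of the moving configuration $\bp$. They converge to those of $\bp^*$. We put $q=e^{2\pi i\mu}$, which stays away from $\pm1$. The constants $c,C>0$ are uniform along the sequence.

\subsection{A twistor transform}
For $t\in S^2$ let $\zeta(t)$ be a non-zero multiple of $e_1+ie_2$, where $(e_1,e_2,t)$ is a positive orthonormal frame. If $z$ and $w$ are the coordinates of $x$ and $t$ in any rotated stereographic chart, we may take
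\begin{equation}\label{eq:zeta}
x\cdot\zeta(t)=\frac{(z-w)(1+\bar zw)}{1+|z|^2}.
\end{equation}
For $t\ne\pm p_j$, regard $t$ as the north pole and let $\varphi$ be the longitude, measured eastwards from $p_j$. The multivalued function
\[
K_j(x,t)=\Big(\frac{x\cdot\zeta(t)}{p_j\cdot\zeta(t)}\Big)^\mu=\Big(\frac{|x\times t|}{|p_j\times t|}\Big)^\mu e^{i\mu\varphi}
\]
is holomorphic in $t$. It satisfies $\Delta K_j=\lambda K_j$ in $x$, because $\zeta$ is null. Hence, with derivatives taken in $x$, the form
\[
\eta=K_j\,\partial f+f\,\bar\partial K_j
\]
is closed. It takes values in a flat line bundle whose monodromy is $-1$ around the points of $\bp$ and $q^{\pm1}$ around $\pm t$.

Near a puncture $o$ with monodromy $\chi\ne1$, the form $\eta$ has a unique primitive $\Theta_o$ which is a section of this bundle. Its value at $x$ is $(\chi-1)^{-1}$ times the integral of $\eta$ over a loop about $o$ based at $x$. Given a path between punctures $o,o'$ and a branch of $\eta$ along it, we define
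\[
\int_o^{o'}\eta=\Theta_o(x)+\int_x^{x'}\eta-\Theta_{o'}(x'),
\]
where $x$ and $x'$ are points of the path near its ends. Differentials of sections have integral zero. Stokes' theorem holds for a simply connected polygon whose vertices are punctures. Indeed, a primitive on the polygon differs from $\Theta_o$ by a constant in each corner, and the integral over a side is the difference of two of these constants.

Define
\[
g_j(t)=\int_{p_j}^{t}\eta,\qquad g_j^*(t)=\int_{p_j}^{-t}\eta,
\]
where both paths lie on the meridian $\varphi=0$ and $K_j>0$ along them. A choice of $w_j^{1/2}$ fixes the branch of $f$ on the first path. We continue this branch to the second path through the east side of $p_j$. Thus $g_j$ and $g_j^*$ are odd functions of $w_j^{1/2}$.

For $t\ne\pm p_j$, the function $g_j$ is defined unless its path meets another point $p_k$. This happens when $t$ lies on the \emph{shadow} $\Sigma_{jk}$, the shortest arc from $p_k$ to $-p_j$. Elsewhere $g_j$ is holomorphic, since it is a combination of integrals over compact contours which can be kept fixed while $t$ varies slightly. Replacing $t$ by $-t$ conjugates $K_j$, and so turns $\eta$ into the conjugate of $d(fK_j)-\eta$. Therefore
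\begin{equation}\label{eq:star}
g_j^*(w)=-\overline{g_j\big(e^{-i\pi}w/|w|^2\big)}.
\end{equation}

\begin{lemma}\label{lem:expansion}
Near $p_j$ we have $g_j=\sum_{m\ge-3/2}c_{j,m}(f)\,w^m$.
\end{lemma}

\begin{proof}
For small $w$, the integral $g_j$ is defined and holomorphic for any complex-valued local solution. On the path $z=\tau w$, $0<\tau<1$, we have
\[
K_j=(1-\tau)^\mu\Big(\frac{1+\tau|w|^2}{1+\tau^2|w|^2}\Big)^\mu,\qquad
\bar\partial K_j=\mu K_j|w|^2\Big(\frac1{1+\tau|w|^2}-\frac\tau{1+\tau^2|w|^2}\Big)d\tau.
\]
So for the solution $u_m$ the form $\eta$ is $w^m\tau^{m-1}(1-\tau)^\mu d\tau$ times an analytic function of $(\tau,|w|^2)$, whose value at $w=0$ is $m$. The primitive $\Theta_{p_j}$ contains only powers of $\tau$ with exponents in $\Z+\frac12$, so our integral is the Hadamard finite part. It equals $w^m$ times a power series in $|w|^2$ with constant term $m\,\mathrm B(m,\mu+1)=\gamma_m$. Being holomorphic, it equals $\gamma_mw^m$.

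For $\bar u_m$ the integral is $\bar w^m$ times a power series in $|w|^2$. It is holomorphic, so it vanishes. Finally, a tail of the expansion of $f$ which is $O(|z|^r)$, $r>0$, contributes $O(|w|^r)$.
\end{proof}

\subsection{Linear relations}
Let $\D_j=\{t:p_j\cdot t\ge0\}=\{|w_j|\le1\}$. For $t\notin C_j$ put $S_j(t)=|g_j(\pm t)|$, with the sign for which $\pm t\in\D_j$. By \eqref{eq:star}, this is the modulus of the integral from $p_j$ to the nearer of the poles $\pm t$.

Fix a small $\delta>0$, and let $D_{jk}$ be the closed disc of radius $\delta$ about $t_{jk}$. Since $\bp^*$ is generic, we may assume that $D_{jk}$ meets no $C_l$ with $l\ne j,k$ and no great circle through two points of $\bp$. We may also assume that the closed $\delta$-discs about the nodes and about the points $\pm p_l$ are pairwise disjoint.

\begin{lemma}\label{lem:relations}\leavevmode
\begin{enumerate}
\item Suppose that $t$ lies on no $C_l$ and on no great circle through two points of $\bp$. With $\sigma=\sgn\prod_{l\ne j}p_l\cdot t$,
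\[
\big|(1+\sigma q)g_j-(1-\sigma q)g_j^*\big|\le2\sum_{l\ne j}|K_j(p_l,t)|\,S_l(t).
\]
\item On $D_{jk}$ put $Q=\sigma_{jk}q$ and $E(t)=K_j(p_k,t)$, with $E(t_{jk})=e^{i\mu d_{jk}}$. Define holomorphic functions $\tilde g_j,\tilde g_j^*$ by
\begin{equation}\label{eq:node}
\tilde g_j-\tilde g_j^*=E(g_k+g_k^*),\qquad Q(\tilde g_j+\tilde g_j^*)=E(g_k-g_k^*).
\end{equation}
For suitable branches of $w_j^{1/2}$ and $w_k^{1/2}$, which are continuous in $\bp$ and independent of $f$ and $\mu$,
\[
|\tilde g_j-g_j|+|\tilde g_j^*-g_j^*|\le Ce^{-c\mu}\max_{l\ne j,k}S_l.
\]
\item If $p_k\in\D_j$, $k\ne j$, then on a neighbourhood $O\Subset\operatorname{int}\D_k$ of $\Sigma_{jk}\cap\D_j$, independent of the term of the sequence, $g_j$ differs from a holomorphic function by at most $Ce^{-c\mu}\sup_O|w_k^{3/2}g_k|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Cut the sphere along the meridian $\varphi=0$. Slit it also along the meridian arc from each $p_l$, $l\ne j$, to the nearer pole. The result is a simply connected polygon. Take the branch of $\eta$ on it for which the integrals from $p_j$ to $t$ and to $-t$ along the edge $\varphi=0$ are $g_j$ and $g_j^*$.

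The branch of $f$ changes sign across each slit, while $\cI_\bp$ is trivial near the poles. The southern slits produce the total sign $\sigma$. Since $N-1$ is odd, the northern slits produce $-\sigma$. So the integrals from $p_j$ to $t$ and to $-t$ along the edge $\varphi=2\pi$ are $-\sigma qg_j$ and $\sigma qg_j^*$. Each side of the slit at $p_l$ contributes a term of modulus $|K_j(p_l,t)|S_l(t)$. Stokes' theorem now gives the claim.

(2) Cut along the full meridians through $p_j$ and $p_k$, and slit at the other points as before. This gives two polygons. On the one to the east of $p_j$, the integrals to $t$ and $-t$ along the western edge are $g_j$ and $g_j^*$. Along its eastern edge they are $Eg_k$ and $-Eg_k^*$, for one of the two branches of $w_k^{1/2}$. The minus sign appears because we pass to the west of $p_k$.

On the second polygon take the branch of $\eta$ for which the integrals along the western edge are $Eg_k$ and $Eg_k^*$. The northern slits now produce the total sign $\sigma_{jk}$, so the integrals along the eastern edge are $Qg_j$ and $-Qg_j^*$. By Stokes' theorem, $g_j$ and $g_j^*$ satisfy \eqref{eq:node} up to the contributions of the slits. If $\delta$ is small, then $|K_j(p_l,t)|\le e^{-c\mu}$ on $D_{jk}$ for $l\ne j,k$. This proves the estimate.

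(3) Take for $O$ a thin simply connected neighbourhood of the arc, which avoids $p_j$, the other shadows $\Sigma_{jl}$, and all the shadows $\Sigma_{kl}$. On $O\setminus\{p_k\}$ the function $G(t)=K_j(p_k,t)g_k(t)$ is holomorphic with monodromy $-q$. The two boundary values of $g_j$ on $\Sigma_{jk}$ come from paths which pass on either side of $p_k$. They equal $\int_{p_j}^{p_k}\eta\pm G$. Hence, for a suitable sign and a suitable branch of $G$ on $O\setminus\Sigma_{jk}$, the function
\[
g_j\pm\frac{2}{1+q}\,G
\]
extends holomorphically to $O\setminus\{p_k\}$.

For fixed $f$ this function is bounded as $t\to p_k$. Indeed, the path from $p_j$ to $t$ can be deformed, keeping its length bounded, so that $|x-t|\le C|x-p_k|$ along it. Near $p_k$ we then have $\eta=O(|x-p_k|^{\mu-5/2})$, and also $G=O(|w_k|^{\mu-3/2})$. So the singularity at $p_k$ is removable. Finally, $|p_k\times t|<|p_j\times t|$ on the closed arc $\Sigma_{jk}\cap\D_j$. Thus $|K_j(p_k,t)|\le Ce^{-c\mu}|w_k|^{3/2}$ if $O$ is thin enough.
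\end{proof}

\subsection{The solution near a node}
We now solve \eqref{eq:node} exactly. Write $d=d_{jk}$ and $\sigma=\sigma_{jk}$. Let $\omega$ be the stereographic coordinate of $t$ centred at $t_{jk}$ in which $p_j=1$ and $p_k=e^{id}$. By \eqref{eq:zeta},
\[
E=e^{i\mu d}\Big(\frac{1-e^{-2id}\omega^2}{1-\omega^2}\Big)^\mu=e^{i\mu d}e^{\mu y^2/2},\qquad y=2\sqrt{\sin d}\;e^{ia}\omega\,\big(1+O(\omega^2)\big),
\]
where $a=\frac\pi4-\frac d2$. The function $y$ is a holomorphic coordinate on $D_{jk}$ which does not depend on $\mu$. We have $\D_j=\{\Re\omega\ge0\}$, $\D_k=\{\Re(e^{-id}\omega)\ge0\}$ and $|a|<\frac\pi4$. So for small $\delta$,
\begin{equation}\label{eq:sectors}
|\arg(\pm y)|\le\tfrac{3\pi}4-c\ \text{ on }D_{jk}\cap\pm\D_j,\qquad |\arg(\mp iy)|\le\tfrac{3\pi}4-c\ \text{ on }D_{jk}\cap\pm\D_k.
\end{equation}

Let $U_\nu(X)=e^{X^2/4}D_\nu(X)$, where $D_\nu$ is the parabolic cylinder function. We use the following facts about this entire function; see \cite[Sections 12.2, 12.8, 12.9]{NIST}:
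\begin{gather}
U_\nu(X)=X^\nu\big(1+O(|X|^{-2})\big)\qquad\text{as }X\to\infty,\ |\arg X|\le\tfrac{3\pi}4-c,\label{eq:pc1}\\
U_\nu(X)=\frac{\Gamma(\nu+1)}{\sqrt{2\pi}}\,e^{-i\pi\nu/2}e^{X^2/2}\big(U_{-\nu-1}(-iX)+e^{i\pi\nu}U_{-\nu-1}(iX)\big),\label{eq:pc2}\\
U_\nu(X)U_{\nu+1}(-X)+U_\nu(-X)U_{\nu+1}(X)=\frac{\sqrt{2\pi}}{\Gamma(-\nu)}\,e^{X^2/2}.\label{eq:pc3}
\end{gather}
The first is locally uniform in $\nu$. The last combines the Wronskian of $D_\nu(\pm X)$ with the recurrence $D_{\nu+1}=\frac X2D_\nu-D_\nu'$.

Put
\[
\chi=\frac{1-Q}{1+Q}=-i\sigma(\tan\pi\mu)^\sigma,\qquad \Gamma_\nu=\frac{\Gamma(\nu+1)}{\sqrt{2\pi}}\,e^{-i\pi\nu/2}(1-\chi),\qquad X=\sqrt\mu\,y.
\]
Suppose that $e^{i\pi\nu}=\beta\chi$ with $\beta=\pm1$. By \eqref{eq:pc2} and the identity $Q(1+\chi)=1-\chi$, the vector
\[
\Psi_\nu=\mu^{-\nu/2}\Big(U_\nu(X),\ \beta U_\nu(-X),\ \Gamma_\nu e^{-i\mu d}U_{-\nu-1}(-iX),\ -\beta\Gamma_\nu e^{-i\mu d}U_{-\nu-1}(iX)\Big)
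\]
solves \eqref{eq:node} when substituted for $(\tilde g_j,\tilde g_j^*,g_k,g_k^*)$.

From now on let $\nu=-\frac12-i\sigma s(\mu)$, so that $-\nu-1=\bar\nu$. Both $\nu$ and $\nu+1$ satisfy the condition above, with opposite signs $\beta$. By \eqref{eq:pc3}, the vectors $\Psi_\nu$ and $\Psi_{\nu+1}$ form a basis of the solutions of \eqref{eq:node} at every point. Hence
\begin{equation}\label{eq:h}
(\tilde g_j,\tilde g_j^*,g_k,g_k^*)=h_0\Psi_\nu+h_1\Psi_{\nu+1},
\end{equation}
where $h_0$ and $h_1$ are holomorphic on $D_{jk}$. The number $\chi$ is imaginary with $|\chi|=e^{\pi\sigma s}$, and $|\Gamma(\frac12+is)|^2=\pi/\cosh\pi s$. Therefore
\[
|\Gamma_\nu|^2=\frac{|\chi|^{-1}(1+|\chi|^2)}{2\cosh\pi s}=1.
\]
By \eqref{eq:sectors} and \eqref{eq:pc1} we have, locally uniformly on $D_{jk}\setminus\{t_{jk}\}$,
\begin{equation}\label{eq:asym}
\begin{aligned}
\tilde g_j&=h_0\big(y^\nu+o(1)\big)+h_1\big(y^{\nu+1}+o(1)\big)&&\text{on }\D_j,\\
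g_k&=h_0\,\Gamma_\nu\,e^{-i\mu d}\mu^{i\sigma s(\mu)}\big((-iy)^{\bar\nu}+o(1)\big)+h_1\,O(\mu^{-1})&&\text{on }\D_k.
\end{aligned}
\end{equation}
Up to the signs of the terms, the same formulas with $-y$ in place of $y$ hold for $\tilde g_j^*$ on $-\D_j$ and for $g_k^*$ on $-\D_k$.

We can now define the constants in \eqref{eq:phase}. Take $\bp=\bp^*$, and evaluate $\nu$ and $\Gamma_\nu$ at $\mu=\alpha$. Near $t_{jk}$, with the branches of Lemma~\ref{lem:relations}(2), we have
\[
Y_j=y^\nu Y_j^0,\qquad Y_k=(-iy)^{\bar\nu}Y_k^0,
\]
where $Y_j^0$ and $Y_k^0$ are holomorphic and non-zero. They have the same modulus at $t_{jk}$. To see this, approach the node along $C_j$ with $p_k\cdot t>0$, and along $C_k$ with $p_j\cdot t>0$. By Lemma~\ref{lem:Y}, $|Y_j|^2$ and $|Y_k|^2$ are both asymptotic to $|T|^\sigma/(|\varpi_{jk}|\dist(t,t_{jk}))$. On the first arc $\arg y\to a+\frac\pi2$, and on the second $\arg(-iy)\to-a-\frac\pi2$. So $|y^\nu|$ and $|(-iy)^{\bar\nu}|$ have the same asymptotics as well. Hence the formula
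\begin{equation}\label{eq:theta}
e^{i\theta_{jk}}=\Gamma_\nu\,\frac{Y_j^0(t_{jk})}{Y_k^0(t_{jk})},\qquad j<k,
\end{equation}
defines a point $\theta\in\T$.

\subsection{Passing to the limit}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
Let $\D_j'$ be obtained from $\D_j$ by removing the open $\delta$-discs about $p_j$ and about the nodes on $C_j$. Each $g_j$ is bounded on $\D_j'$. By Lemma~\ref{lem:expansion} and unique continuation, it does not vanish identically there. Rescale $f$ so that
\begin{equation}\label{eq:normalise}
\max_j\ \sup_{\D_j'}|g_j|=1.
\end{equation}
Here and below, the shadows are omitted from the domain of $g_j$.

\emph{Step 1: uniform bounds.} On the $\delta$-disc about $p_j$ the function $w_j^{3/2}g_j$ is holomorphic, so it is uniformly bounded by the maximum principle.

On $D_{jk}$ we have $S_l\le1$ for $l\ne j,k$. Hence $\tilde g_j-g_j$ and $\tilde g_j^*-g_j^*$ tend to zero uniformly. On $\partial D_{jk}$ we also have $S_j,S_k\le1$. By \eqref{eq:asym} and its counterpart on the opposite hemispheres, this gives
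\[
|h_0|\le C+C\mu^{-1}|h_1|,\qquad |h_1|\le C+C|h_0|\qquad\text{on }\partial D_{jk}.
\]
So $h_0$ and $h_1$ are uniformly bounded on $\partial D_{jk}$, and therefore on $D_{jk}$. We apply this to all ordered pairs $(j,k)$. It follows that $w_j^{3/2}g_j$ is uniformly bounded on compact subsets of $\D_j$ which contain no node of $C_j$.

Now let $t_0\in C_j$ be a point other than a node. For $l\ne j$ it does not lie on $C_l$, and by genericity it differs from $\pm p_l$. So near $t_0$ all the $S_l$ are uniformly bounded and $|K_j(p_l,t)|\le e^{-c\mu}$ for $l\ne j$. Lemma~\ref{lem:relations}(1) gives
\begin{equation}\label{eq:jump}
(1+\sigma q)g_j-(1-\sigma q)g_j^*=O(e^{-c\mu})\qquad\text{near }t_0.
\end{equation}
Outside $\D_j$ we have $|g_j^*|=S_j$. Hence $g_j$ is uniformly bounded on a full neighbourhood of $t_0$.

\emph{Step 2: convergence.} By Lemma~\ref{lem:relations}(3), near its shadows $g_j$ differs from a holomorphic function by $o(1)$. We apply Montel's theorem and pass to a subsequence. Then $w_j^{3/2}g_j$ converges to a holomorphic function $w_j^{3/2}g_j^\infty$, locally uniformly near every point of $\D_j$ other than the nodes on $C_j$. The functions $h_0,h_1$ converge in the interior of each $D_{jk}$ to limits $h_0^\infty,h_1^\infty$. By \eqref{eq:normalise}, some $g_j^\infty$ is non-zero.

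\emph{Step 3: the limit.} Put $R_j=g_j^\infty/Y_j$. This function is single-valued and holomorphic for $0<|w|<1$, with a pole of order at most $n+1$ at $0$. By \eqref{eq:jump} and \eqref{eq:star},
\[
g_j^\infty=i\sigma T^\sigma\,\overline{(g_j^\infty)^\vee}\qquad\text{on $C_j$ away from the nodes}.
\]
Comparing with Lemma~\ref{lem:Y}, we obtain $R_j(-w)=\overline{R_j(w)}$ there. By hypothesis, $e^{-i\mu d_{jk}}\mu^{i\sigma_{jk}s(\mu)}$ converges to $e^{i(\Phi_{jk}-\theta_{jk})}$ for $j<k$. Near $t_{jk}$, formulas \eqref{eq:asym} therefore give
\[
R_j=\frac{h_0^\infty+yh_1^\infty}{Y_j^0}\ \text{ on }\D_j,\qquad R_k=\Gamma_\nu\,e^{i(\Phi_{jk}-\theta_{jk})}\,\frac{h_0^\infty}{Y_k^0}\ \text{ on }\D_k.
\]
Formulas of the same shape, with $j$ and $k$ exchanged, hold near $t_{kj}$. So $R_j$ is continuous up to the whole unit circle. By the reflection principle, $R_j\in\cP_{n+1}$. Setting $y=0$ and using \eqref{eq:theta}, we find $R_k(t_{jk})=e^{i\Phi_{jk}}R_j(t_{jk})$. Thus $R$ is a non-zero element of $W_{n+1}(\Phi)$. Finally, $\bc(f)\to\bc(R)$ by Lemma~\ref{lem:expansion} and Cauchy's formula.
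\end{proof}

\section{Density}\label{sec:density}

In this section we prove the theorems stated in the introduction. Fix a product chart of $(S^2)^N$ around $\bp^*$. We first show that critical eigensections exist wherever the phases are close to a regular point.

\begin{proposition}\label{prop:exist}
Suppose that $\Phi(\bp,\mu)\to\Phi^*$ along an admissible sequence, where $\Phi^*$ is regular. Then there are pairs $(\bp',\mu')$ with
\[
\dist(\bp',\bp)=o(1/\mu),\qquad \mu'-\mu=o(1/\log\mu),
\]
which eventually carry minimal non-degenerate critical eigensections.
\end{proposition}

\begin{proof}
We have $s'(\alpha)=2/\sin2\pi\alpha\ne0$. So for bounded $\tau$ there is $\mu_\tau=\mu+O(\tau/\log\mu)$, continuous in $\tau$, with $s(\mu_\tau)=s(\mu)+\tau/\log\mu$. For $v\in\cV$ put $\bp_v=\bp+v/\mu$ in our chart. By \eqref{eq:phase}, $\Phi(\bp_v,\mu_\tau)\to\Phi^{v,\tau}$ uniformly for bounded $(v,\tau)$. Define
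\[
F(v,\tau,u)=\pr_{\cL(\bp_v,\mu_\tau)}(\bc^*+u)\mod\cZ
\]
on a small closed ball about $0$ on which $W_{n-3}(\Phi^{v,\tau})=0$. Apply Corollary~\ref{cor:limit} along arbitrary convergent sequences of $(v,\tau)$. It shows that $F\to F_\infty$ uniformly on the ball, and that $\bc$ is eventually injective on all the spaces $\cM(\bp_v,\mu_\tau)$. Then $F$ is continuous by Proposition~\ref{prop:jets}.

By Proposition~\ref{prop:transverse}, $F_\infty$ has Brouwer degree $\pm1$ on every small ball about $0$. Hence $F$ eventually has zeros $(v,\tau,u)$ which tend to $0$. Put $(\bp',\mu')=(\bp_v,\mu_\tau)$. We obtain sections $f\in\cM(\bp',\mu')$ with $\bc(f)\in\cZ$ and $\bc(f)\to\bc^*$.

Thus $c_{-3/2}(f)=c_{1/2}(f)=0$ and $c_{j,-1/2}(f)=\overline{x_j^*(\xi)b_j}$, where $\xi\to0$ and $x_j^*$ denotes $x_j$ for the configuration $\bp^*$. Apply Proposition~\ref{prop:rotation} with this same vector $\xi$. Since $c_{j,3/2}(f)\to b_j$, it gives
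\[
\sum_j|x_j^*(\xi)b_j|^2=o(|\xi|^2).
\]
The left hand side is a positive definite quadratic form in $\xi$. So eventually $\xi=0$, and $f$ is a critical eigensection. It is non-degenerate because no $b_j$ vanishes.

The map $\bc$ identifies the eigenspace of $f$ with $\cL(\bp',\mu')\cap\{c_{-3/2}=c_{-1/2}=0\}$. The dimension of such an intersection is upper semicontinuous, so it is eventually at most $\dim W_{n-1}(\Phi^*)=4$. On the other hand, the eigenspace contains $f$ and all the $L_\xi f$, and $a_{j,1/2}(L_\xi f)=\frac32x_j(\xi)a_{j,3/2}(f)$. So its dimension is at least four, and $f$ is minimal.
\end{proof}

There are $\binom N2$ phases, but only $2N-3$ parameters in the configuration modulo rotations. The phases nevertheless equidistribute, because no non-trivial linear combination of the distances has vanishing Hessian. Write $\mathbf d(\bp)=(d_{jk})_{j<k}$.

\begin{proposition}\label{prop:equi}
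For every $\varepsilon>0$ there are $c_0,C_0>0$ and a neighbourhood $U_0$ of $\bp^*$ with the following property. For all $\mu\ge1$, all $\Psi\in\T$, and all coordinate balls $B\subset U_0$ of radius $r\ge C_0\mu^{-1/2}$,
\[
\vol\{\bp\in B:\ \dist_\T(\mu\,\mathbf d(\bp),\Psi)<\varepsilon\}\ge c_0\vol B.
\]
\end{proposition}

\begin{proof}
Choose a real trigonometric polynomial $P$ on $\T$ which lies below the indicator function of the $\varepsilon$-ball about $0$ and has positive mean $2c_0$. Let $\mathbf m=(m_{jk})$ be one of its finitely many non-zero frequencies, with $m_{jk}\ne0$, say. Move $p_j$ and $p_k$ towards $t_{jk}$ by angles $\phi$ and $\phi'$. The cosine of their distance becomes $\cos\phi\cos\phi'\cos d_{jk}+\sin\phi\sin\phi'$. No other distance depends on both points, so
\[
\partial_\phi\partial_{\phi'}(\mathbf m\cdot\mathbf d)=-m_{jk}/\sin d_{jk}\ne0\qquad\text{at }\phi=\phi'=0.
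\]
Hence the Hessian of $\mathbf m\cdot\mathbf d$ in the product chart is non-zero at $\bp^*$. So there is a direction $e$ with $|\partial_e^2(\mathbf m\cdot\mathbf d)|\ge c$ on a neighbourhood $U_0$.

Van der Corput's lemma \cite[Chapter VIII, Proposition 2]{Stein} states that $|\int_Ie^{i\mu\psi}|\le C(c\mu)^{-1/2}$ on any interval $I$ where $|\psi''|\ge c$. Apply it on the chords of $B$ parallel to $e$. The mean of $e^{i\mu\,\mathbf m\cdot\mathbf d}$ over $B$ is then $O(\mu^{-1/2}/r)$. If $C_0$ is large, it follows that the mean of $P(\mu\mathbf d-\Psi)$ over $B$ is at least $c_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Consider an admissible sequence of critical pairs, and let $\Phi$ be a limit point of the phases. Apply Proposition~\ref{prop:limit} to the critical eigensections. The limit $R\ne0$ has $c_m(R)=0$ for $m\le\frac12$, so $R\in W_0(\Phi)$. Its components are real constants with $R_k=e^{i\Phi_{jk}}R_j$. Hence $\Phi\in\Lambda$. For the converse, split the sequence according to the nearest point of $\Lambda$ and apply Propositions~\ref{prop:regular} and~\ref{prop:exist}.
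\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:dense} and~\ref{thm:count}]\label{pf:main}
Choose a regular point $\Phi^*$ by Proposition~\ref{prop:regular}. Arguing by contradiction with Proposition~\ref{prop:exist}, we find $\varepsilon>0$ with the following property. Suppose that $\ell>1/\varepsilon$ is an integer and that
\begin{equation}\label{eq:good}
\dist(\bp,\bp^*)<\varepsilon,\qquad|\mu-\ell-\alpha|<\varepsilon,\qquad\dist_\T\big(\Phi(\bp,\mu),\Phi^*\big)<\varepsilon.
\end{equation}
Then some pair $(\bp',\mu')$ with $\dist(\bp',\bp)\le1/\ell$ and $|\mu'-\mu|\le1/\log\ell$ carries a minimal non-degenerate critical eigensection.

For fixed $\mu$, the last condition in \eqref{eq:good} has the form $\dist_\T(\mu\,\mathbf d(\bp),\Psi)<\varepsilon$, where $\Psi$ does not depend on $\bp$. Take $\mu=\ell+\alpha$, and apply Proposition~\ref{prop:equi} to the ball of radius $C_0\mu^{-1/2}$ about $\bp^*$. For large $\ell$ this ball contains a configuration satisfying \eqref{eq:good}. This proves Theorem~\ref{thm:count}(1). Since $\bp^*$ is an arbitrary generic configuration, Theorem~\ref{thm:dense} follows.

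For Theorem~\ref{thm:count}(2), fix a small ball $B\Subset U\cap U_0$ about $\bp^*$ and a small interval $J'\Subset J$ about $\alpha$. By Proposition~\ref{prop:equi} and Fubini's theorem, for large $\ell$ the pairs in $B\times(\ell+J')$ which satisfy \eqref{eq:good} form a set of measure at least $c_0|J'|\vol B$. This set is covered by the tubes
\[
\big\{(\bp,\mu):\ \dist\big(\bp,\mathrm{SO}(3)\,\bp'\big)\le1/\ell,\ |\mu-\mu'|\le1/\log\ell\big\},
\]
where $(\bp',\mu')\in U\times(\ell+J)$ runs over the pairs which carry a minimal non-degenerate critical eigensection. A tube depends only on the rotation class of $(\bp',\mu')$, and its measure is $O(\ell^{3-2N}/\log\ell)$. Hence there are at least $c\,\ell^{4n-3}\log\ell$ rotation classes.
\end{proof}

\end{document}
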